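\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\In}{\mathrm{in}}
\newcommand{\Out}{\mathrm{out}}

\title{Limit of approximate equilibrium payoffs in stochastic games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\citet{BK76} showed that the values of a finite zero-sum stochastic game converge as the players become patient. In the non-zero-sum case, \citet{RZ20} showed that the set of Nash equilibrium payoffs may diverge, and the folk theorems that give convergence assume that the initial state has no long-run effect. This paper proves that an arbitrarily small slack in the incentive constraints restores convergence in general. In every finite stochastic game, with any number of players and no correlation device, the set of $\epsilon$-equilibrium payoffs converges for all $\epsilon>0$ outside a countable set. The limit is the same for Cesaro means, for Abel means, and for all weights that vary slowly in the sense of \citet{Z16}. Exceptional values of $\epsilon$ can occur, and the result has no uniform version.
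\end{abstract}

\section*{Notations}
\begin{itemize}
\item $\N^*:=\{1,2,\dots\}$, and $\Delta(C)$ is the set of probabilities on a countable set $C$.
\item $|\cdot|$ is the Euclidean norm, $\dist$ is the associated distance to a set, and $d_H$ is the Hausdorff distance.
\item Vectors are compared coordinatewise. A real number added to a vector is added to each coordinate.
\item A function $G$ is \textit{semiconvex} if $G(z)+C|z|^2$ is convex for some $C>0$.
\end{itemize}

\section*{Introduction}

In a stochastic game \citep{SH53}, the actions of the players determine both their stage payoffs and the law of the next state. We consider finite games in which states and actions are publicly observed. Given weights $\pi\in\Delta(\N^*)$, a stream of payoffs $(g_m)$ is evaluated by $\sum_m\pi_mg_m$. Uniform weights give the $n$-stage game, and geometric weights give the $\lambda$-discounted game.

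In the zero-sum case, the $n$-stage and discounted values have a common limit \citep{BK76}. \citet{Z16} proved that the weighted values tend to the same limit when the weights vary slowly enough. The corresponding question for non-zero-sum games is whether the set of equilibrium payoffs has a limit, and whether this limit depends on the evaluation. The literature gives two kinds of answers:
\begin{itemize}
\item[-] Folk theorems identify the limit under structural assumptions. See \citet{D95}, \citet{FY11} and \citet{HSTV11} for discounted games, and \citet{M15} for finite horizons. These assumptions make the long-run possibilities of the players independent of the initial state, and thus exclude even the standard absorbing games.
\item[-] Without such assumptions, \citet{RZ20} proved that stationary equilibrium payoffs converge, but that the set of all Nash equilibrium payoffs may diverge, already with two players.
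\end{itemize}
It remains to know whether this divergence is a feature of exact equilibria only, or whether it persists for $\epsilon$-equilibria, in the spirit of \citet{R80}. To our knowledge this was open, even for two players. The question is distinct from the existence of equilibria in the undiscounted game (see \citet{V00}, and the recent preprint \citet{LA26}). Indeed, a limit of discounted equilibrium payoffs need not be a uniform equilibrium payoff \citep{S86}.

We answer the question for all finite stochastic games. Any strategy profile of a game with patient players can be imitated in any other such game with the same data, with almost the same payoffs and almost no additional gain from deviating. Consequently, approximate equilibrium payoffs converge, and their limit does not depend on the evaluation. The result concerns Nash equilibria, not subgame-perfect ones, and it gives neither a rate nor a formula for the limit.

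The proof builds on the method of \citet{Z16}, which refines an argument of Neyman \citep[Theorem C.8]{S02}. At each stage, the weighted game is compared with the discounted game whose rate is the current relative weight. The errors add up to a small amount because the discounted value is a Puiseux series in the rate. This cannot be done directly here, since sets of equilibrium payoffs are not semialgebraic in the rate. Our main step is to do it locally. Near a well-chosen payoff vector, we replace these sets by a control problem with finitely many states, whose value is semialgebraic.

The other tools are borrowed. Promised payoffs come from \citet{APS90}. Half-relaxed limits, sup-convolutions, Jensen's lemma and perturbed test functions come from the theory of viscosity solutions \citep{CIL92,E89}, whose methods were applied to zero-sum repeated games by \citet{CLS12}. The identification of a deviating player is due to \citet{AGHSS24}.

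Section \ref{gen} gives the model. Section \ref{asy} proves the convergence theorem, and Section \ref{uni} explains why it has no uniform counterpart.

\section{Generalities}\label{gen}
\subsection{Model of stochastic game}
A stochastic game $\Gamma$ consists of:
\begin{itemize}
\item[-] a finite set $N$ of $d$ players, and a finite state space $K$,
\item[-] a finite action set $A^i$ for each $i\in N$, with $A:=\prod_iA^i$,
\item[-] payoffs $g:K\times A\to[-1,1]^N$ and transitions $q:K\times A\to\Delta(K)$.
\end{itemize}
At stage $m$, in state $k_m$, the players choose their actions independently. The action profile $a_m$ yields the payoff $g_m:=g(k_m,a_m)$. The next state has law $q(k_m,a_m)$, and everyone observes $(a_m,k_{m+1})$. A strategy of Player $i$ maps finite histories to $\Delta(A^i)$. For an initial state $k$, a strategy profile $\sigma$ and $\pi\in\Delta(\N^*)$, let
\[
\gamma_\pi(k,\sigma):=\E^k_\sigma\Big(\sum_{m\ge1}\pi_mg_m\Big),\qquad
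\beta^i_\pi(k,\sigma):=\max_{\tau^i}\gamma^i_\pi(k,\tau^i,\sigma^{-i}).
\]
The set of profiles is compact in the product topology, and $\gamma_\pi$ and $\beta_\pi$ are continuous on it. The profile $\sigma$ is an \textit{$\epsilon$-equilibrium} if $\beta_\pi(k,\sigma)\le\gamma_\pi(k,\sigma)+\epsilon$. The set of payoffs of $\epsilon$-equilibria is denoted by $E^\epsilon_\pi(k)$. For $\epsilon>0$ it is nonempty, by Nash's theorem applied to a truncation of the game. We use the subscript $n$ when $\pi_m=n^{-1}1_{m\le n}$, and the subscript $\lambda$ when $\pi_m=\lambda(1-\lambda)^{m-1}$.

Let $X:=\prod_i\Delta(A^i)$. A state $k$ and $x\in X$ induce a probability on the set $A\times K$ of \textit{outcomes} $(a,k')$. The corresponding expectation is $\E^k_x$, and it is $\E^k_{a^i,x^{-i}}$ when Player $i$ plays $a^i$ instead of $x^i$.

\subsection{Two results in the literature}
\begin{definition}[\citealp{Z16}]
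For $s>0$, the \textit{$s$-impatience} of $\pi$ is $I_s(\pi):=\sum_{m\ge1}|\pi_{m+1}^s-\pi_m^s|$.
\end{definition}
For nonincreasing weights, $I_s(\pi)=\pi_1^s$. Hence the condition $I_s(\pi)\to0$ covers both $n\to\infty$ and $\lambda\to0$.

\begin{theorem}[\citealp{Z16}]\label{thZ}
In every finite zero-sum stochastic game, there is $s>0$ such that the value of the weighted game converges as $I_s(\pi)\to0$. In some game, this fails for every $s>1/2$.
\end{theorem}

\begin{theorem}[\citealp{RZ20}]\label{thRZ}
In some finite two-player stochastic game, $E^0_\lambda(k)$ has no Hausdorff limit as $\lambda\to0$.
\end{theorem}

\section{Asymptotic approach}\label{asy}
\subsection{A convergence theorem}
\begin{theorem}\label{main}
There exists $s\in(0,1]$, depending only on the numbers of players, states and actions, with the following property. For all $\delta>0$ there is $\alpha>0$ such that, if $I_s(\pi)\le\alpha$ and $I_s(\pi')\le\alpha$, then for every state $k$ and every profile $\sigma$ there is a profile $\sigma'$ with
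\[
\|\gamma_{\pi'}(k,\sigma')-\gamma_\pi(k,\sigma)\|_\infty\le\delta
\quad\text{and}\quad
\beta_{\pi'}(k,\sigma')\le\beta_\pi(k,\sigma)+\delta .
\]
\end{theorem}
From now on, ``$\pi\to0$'' means $I_s(\pi)\to0$.

\begin{corollary}\label{cor}
Let $k\in K$.
\begin{itemize}
\item[(i)] For all $\epsilon>0$ outside a countable set, $E^\epsilon_\pi(k)$ has a Hausdorff limit as $\pi\to0$. In particular, $E^\epsilon_n(k)$ and $E^\epsilon_\lambda(k)$ converge to the same set.
\item[(ii)] There is a nonempty compact set $E(k)$ such that
\[
\lim_{\epsilon\to0^+}\ \limsup_{\pi\to0}\ d_H\big(E^\epsilon_\pi(k),E(k)\big)=0 .
\]
\end{itemize}
\end{corollary}
\begin{proof}
Let $E^+(\epsilon)$ and $E^-(\epsilon)$ be the sets of $z$ such that $\dist(z,E^\epsilon_\pi(k))$ has respectively lower limit $0$ and limit $0$ as $\pi\to0$. They are compact, and $E^+(\epsilon)\ne\emptyset$. Hausdorff convergence holds when they coincide. By Theorem \ref{main},
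\[
E^-(\epsilon)\subset E^+(\epsilon)\subset E^-(\epsilon')\qquad\text{for }0<\epsilon<\epsilon'.
\]
The functions $\epsilon\mapsto\dist(z,E^+(\epsilon))$, $z\in\mathbb{Q}^N$, are monotone. Outside a countable set they are all continuous, and at such a point the above inclusions give $E^+(\epsilon)=E^-(\epsilon)$. This proves (i).

Let $E(k):=\bigcap_{\epsilon>0}E^+(\epsilon)$. Then $E(k)\subset E^-(\epsilon)$ for all $\epsilon>0$. Hence the upper limit in (ii) is at most $d_H(E^+(\epsilon),E(k))$, which vanishes with $\epsilon$.
\end{proof}

\begin{remark}
In a zero-sum game, $\epsilon$-equilibrium payoffs are within $\epsilon$ of the value. Thus Corollary \ref{cor} contains the theorem of \citet{BK76}, and by Theorem \ref{thZ} one cannot in general take $s>1/2$. By Theorem \ref{thRZ}, one cannot take $\epsilon=0$ in (i).
\end{remark}

We begin the proof of Theorem \ref{main} with two reductions. First, add $2d$ players who have a single action, with payoffs $g^i$ and $-g^i$, $i\in N$. For them, $\beta_\pi$ equals $\pm\gamma^i_\pi$. It is therefore enough to prove the inequality on $\beta$, in every game. We set
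\[
D_\pi(k):=\{b\in\R^N \mid \beta_\pi(k,\sigma)\le b\text{ for some }\sigma\},
\]
which is a closed set.

Second, let $\tilde\pi_m:=(1-\eta)\pi_m+\eta2^{-m}$. Replacing $\pi$ by $\tilde\pi$ changes each coordinate of $\beta_\pi$ by at most $2\eta$. Since $s\le1$, we have $I_s(\tilde\pi)\le I_s(\pi)+2\eta^s\sum_m2^{-ms}$. Hence \textit{we may assume that all weights are strictly positive}, and we do so until the end of Subsection \ref{comp}.

\subsection{Slowly varying discount rates}
For $r\ge0$ and $\theta\in(0,1)$, let
\[
\Pi_r:=\sum_{m>r}\pi_m,\qquad \pi^{[r]}:=\Big(\frac{\pi_{m+r}}{\Pi_r}\Big)_{m\ge1},\qquad
\lambda_r:=\frac{\pi_{r+1}}{\Pi_r},\qquad R(\theta):=\min\{r\mid\Pi_r\le\theta\}.
\]
Thus $\Pi_{r+1}=(1-\lambda_r)\Pi_r$. We have $\sup_m\pi_m^s\le I_s(\pi)$ and $I_s(\pi^{[r]})\le\Pi_r^{-s}I_s(\pi)$. Consequently, when $\pi\to0$ and $\theta$ is fixed,
\begin{equation}\label{shift}
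\Pi_{R(\theta)}\to\theta,\qquad\text{and}\qquad \pi^{[r]}\to0,\ \ \lambda_r\to0\quad\text{uniformly in }r\le R(\theta).
\end{equation}

\begin{definition}
A map $\lambda\mapsto c_\lambda$ from $(0,1)$ to a Euclidean space is \textit{$s$-regular} if, for some $C$, $\|c_\lambda-c_{\lambda'}\|_\infty\le C|\lambda^s-\lambda'^s|$ for all small $\lambda,\lambda'$. Its limit at $0$ is then denoted by $c_0$.
\end{definition}

\begin{lemma}\label{puiseux}
Assume that $(\xi,\lambda)\mapsto c^\xi_\lambda$ is semialgebraic, and that each $c^\xi$ is bounded on $(0,1)$. There is $s_0>0$ such that every $c^\xi$ is $s$-regular for all $s\le s_0$.
\end{lemma}
\begin{proof}
Consider one coordinate of $c^\xi$. Its graph is defined by sign conditions on polynomials in two variables, whose number and degrees are bounded independently of $\xi$. The graph has empty interior, so the product of those polynomials that are not identically zero vanishes on it. Let $M$ bound the degree of this product. By Puiseux's theorem and boundedness, near $0$ the coordinate is a convergent power series in $\lambda^{1/M'}$ for some $M'\le M$. Take $s_0=1/M$.
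\end{proof}

Lemma \ref{puiseux} will be applied to two families, one in Lemma \ref{minmax} and one in Step 2 of Subsection \ref{comp}. With $g$ and $q$ counted among the parameters, both families are determined by the numbers of players, states and actions. \textit{We fix $s\in(0,1]$ small enough for both.} The next lemma is the key estimate of \citet{Z16}.

\begin{lemma}\label{var}
If $c$ is $s$-regular and $\theta\in(0,1)$, then $\sum_{r<R(\theta)}\|c_{\lambda_{r+1}}-c_{\lambda_r}\|_\infty\to0$ as $\pi\to0$.
\end{lemma}
\begin{proof}
We have
\[
|\lambda_{r+1}^s-\lambda_r^s|\le\Pi_{r+1}^{-s}|\pi_{r+2}^s-\pi_{r+1}^s|+\pi_{r+1}^s(\Pi_{r+1}^{-s}-\Pi_r^{-s}).
\]
The sum over $r<R(\theta)$ is at most $2\Pi_{R(\theta)}^{-s}I_s(\pi)$, and (\ref{shift}) concludes.
\end{proof}

Let $x\in X$ be the first mixed action of $\sigma$ in state $k$, and let $\sigma_{a,k'}$ be its continuation after the outcome $(a,k')$. Then
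\begin{equation}\label{dyn}
\beta^i_\pi(k,\sigma)=\max_{a^i}\E^k_{a^i,x^{-i}}\Big(\lambda_0g^i(k,a)+(1-\lambda_0)\beta^i_{\pi^{[1]}}(k',\sigma_{a,k'})\Big).
\end{equation}
The \textit{minmax} of Player $i$ is $v^i_\pi(k):=\min_\sigma\beta^i_\pi(k,\sigma)$. For discounted and $n$-stage games, the following lemma is due to \citet{N03}.

\begin{lemma}\label{minmax}
As $\pi\to0$, $v_\pi(k)$ converges to some $v(k)\in[-1,1]^N$.
\end{lemma}
\begin{proof}
Let $\Psi(\lambda,f)(k):=\min_{x\in X}\max_{a^i}\E^k_{a^i,x^{-i}}(\lambda g^i(k,a)+(1-\lambda)f(k'))$. This is a $(1-\lambda)$-contraction in $f$, and (\ref{dyn}) gives $v^i_\pi=\Psi(\lambda_0,v^i_{\pi^{[1]}})$. Its fixed point $v^i_\lambda$ is semialgebraic in $(g,q,\lambda)$ by the Tarski--Seidenberg theorem, hence $s$-regular. Moreover,
\[
\|v^i_{\pi^{[r]}}-v^i_{\lambda_r}\|_\infty\le(1-\lambda_r)\big(\|v^i_{\pi^{[r+1]}}-v^i_{\lambda_{r+1}}\|_\infty+\|v^i_{\lambda_{r+1}}-v^i_{\lambda_r}\|_\infty\big).
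\]
Iterating up to $R(\theta)$ and using Lemma \ref{var}, we get $\|v^i_\pi-v^i_{\lambda_0}\|_\infty\le2\theta+o(1)$, for every $\theta$.
\end{proof}

\subsection{Promises}
\begin{definition}
Let $\lambda\in(0,1)$. A \textit{$\lambda$-move} at state $k$ is a pair $(x,y)$, with $x\in X$ and $y:A\times K\to[-2,2]^N$, such that
\begin{equation}\label{move}
\E^k_{a^i,x^{-i}}\big(\lambda g^i(k,a)+y^i(a,k')\big)=0\qquad\text{for all }i\in N,\ a^i\in A^i .
\end{equation}
After the outcome $(a,k')$, it turns a \textit{promise} $z\in\R^N$ into the promise
\[
z':=\frac{z+y(a,k')}{1-\lambda}.
\]
\end{definition}
By (\ref{move}), whatever Player $i$ does, the expectation of $\lambda g^i+(1-\lambda)z'^i$ is $z^i$. When a move is given, we write $\E$ for $\E^k_x$ and regard $y$ and $z'$ as random vectors. Note that $\E y=-\lambda\E g$.

We now define two functions. The first measures how far a promise is from being kept exactly:
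\[
u_\pi(z,k):=\dist(z,D_\pi(k))^2,\qquad u:=\liminf_{\pi\to0}u_\pi .
\]
The functions $u_\pi(z,k)-|z|^2$ are concave in $z$, hence so is $u(z,k)-|z|^2$. Since $D_\pi(k)\subset\{b\ge v_\pi(k)\}$, Lemma \ref{minmax} gives
\begin{equation}\label{ir}
z\ge v(k)-\sqrt{u(z,k)}.
\end{equation}

\begin{lemma}\label{super}
For all $(\pi,z,k)$, there is a $\lambda_0$-move at $k$ such that, for every outcome,
\[
(1-\lambda_0)^2u_{\pi^{[1]}}(z',k')\le u_\pi(z,k).
\]
\end{lemma}
\begin{proof}
Let $b$ be a point of $D_\pi(k)$ nearest to $z$, and let $\sigma$ satisfy $\beta_\pi(k,\sigma)\le b$. Let $x$ be the first mixed action of $\sigma$, and $\beta'(a,k'):=\beta_{\pi^{[1]}}(k',\sigma_{a,k'})$. Let $\mu^i(a^i)$ be the expectation in (\ref{dyn}), so that $\mu^i(a^i)\le b^i$. Set
\[
y^i(a,k'):=(1-\lambda_0)\beta'^i(a,k')-\mu^i(a^i).
\]
Then $(x,y)$ is a $\lambda_0$-move. The vector $(b+y)/(1-\lambda_0)$ is at least $\beta'$, so it lies in $D_{\pi^{[1]}}(k')$. Its distance to $z'$ is $|z-b|/(1-\lambda_0)$.
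\end{proof}

The second function allows promises to be abandoned, at a cost. Fix $\zeta\in(0,1/4]$.

\begin{definition}
A \textit{scheme} for $(\pi,z,k)$ is a finite tree of histories with root $k$. Each non-terminal history with $r$ completed stages carries a $\lambda_r$-move at its last state, and all its one-stage extensions belong to the tree. The root carries the promise $z$, and the moves determine the other promises. We require that each of these other promises be at least $v(k')-4\zeta$, where $k'$ is the current state. The \textit{cost} of the scheme is $\E(\Pi_T^2)$, where $T$ is the number of stages played until a leaf is reached, when the players use the mixed actions of the moves.
\end{definition}

Let $W_\pi(z,k)$ be $\zeta^2$ times the infimum of the costs. The tree reduced to its root has cost $1$, so $0\le W_\pi\le\zeta^2$. Define
\[
w_\pi(z,k):=\sup_{\xi\in\R^N}\big\{W_\pi(z+\xi,k)-|\xi|^2\big\},\qquad w:=\limsup_{\pi\to0}w_\pi .
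\]
Then $W_\pi\le w_\pi\le\zeta^2$, and the supremum may be restricted to $|\xi|\le\zeta$. The functions $w_\pi(z,k)+|z|^2$ and $w(z,k)+|z|^2$ are convex in $z$. The families $(u_\pi)$ and $(w_\pi)$ are equi-Lipschitz on bounded sets. Hence, as $\pi\to0$,
\begin{equation}\label{relax}
u_\pi\ge u-o(1)\quad\text{and}\quad w_\pi\le w+o(1),\qquad\text{uniformly on bounded sets.}
\end{equation}

\begin{lemma}\label{sub}
Assume that $\lambda_0\le1/2$. Consider a promise $z$ and a $\lambda_0$-move at $k$ such that $z'\ge v(k')-2\zeta$ for every outcome. Then $w_\pi(z,k)\le(1-\lambda_0)^2\,\E\,w_{\pi^{[1]}}(z',k')$.
\end{lemma}
\begin{proof}
Let $|\xi|\le\zeta$ and $\xi':=\xi/(1-\lambda_0)$. The move turns $z+\xi$ into $z'+\xi'\ge v(k')-4\zeta$. Following it by almost optimal schemes, we obtain
\[
W_\pi(z+\xi,k)-|\xi|^2\le(1-\lambda_0)^2\,\E\big(W_{\pi^{[1]}}(z'+\xi',k')-|\xi'|^2\big).\qedhere
\]
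\end{proof}

The core of the paper is the next proposition, proved in Subsection \ref{comp}. It bounds an upper limit by a lower limit.

\begin{proposition}\label{comparison}
We have $w\le u$.
\end{proposition}

To turn a scheme into a strategy profile, the players must agree on whom to punish when it stops early. The following lemma is a form of the theorem of \citet{AGHSS24}. We recall their argument, since our game has chance moves.

\begin{lemma}\label{blame}
Fix an initial state and a profile $\sigma$. Let $H$ be a finite set of histories, none of which extends another, with $\PP_\sigma(H)\le\epsilon$. There is a map $j:H\to N$ such that, for all $i$ and $\tau^i$,
\[
\PP_{\tau^i,\sigma^{-i}}(\{h\in H\mid j(h)\ne i\})\le d^2\sqrt\epsilon .
\]
\end{lemma}
\begin{proof}
Consider the zero-sum game in which a minimizer chooses $\mu:H\to\Delta(N)$ and a maximizer chooses $(\tau^i)_{i\in N}$. With $P_i:=\PP_{\tau^i,\sigma^{-i}}$, the payoff is $\sum_i\sum_{h\in H}P_i(h)(1-\mu_h(i))$. By Kuhn's theorem, the possible vectors $(P_i(h))_{i,h}$ form a convex compact set, so the minmax theorem applies.

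Given $(\tau^i)_i$, let the minimizer select at $h$ a player who maximizes $P_i(h)$. The payoff is then at most $\sum_{\{i,l\}}\sum_h\sqrt{P_i(h)P_l(h)}$, where $\{i,l\}$ ranges over pairs of distinct players. The probability of a history is a product of one factor for each player and one for the transitions. Hence $P_i(h)P_l(h)=\PP_\sigma(h)\,\PP_{\tau^i,\tau^l,\sigma^{-il}}(h)$. By the Cauchy--Schwarz inequality, the payoff is at most $d^2\sqrt\epsilon/2$.

Now let $\mu$ be optimal, and let $j(h)$ maximize $\mu_h$. If $j(h)\ne i$, then $1-\mu_h(i)\ge1/2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the statement fails for some $\delta>0$. By compactness, there are a state $k$, a vector $b$, and sequences $\tilde\pi\to0$ and $\pi\to0$, along which $\dist(b,D_{\tilde\pi}(k))\to0$ and $b+\delta/2\notin D_\pi(k)$. Choose $\zeta\le\delta/10$. We have $u(b,k)=0$. Thus $b\ge v(k)$ by (\ref{ir}), and $W_\pi(b,k)\to0$ by Proposition \ref{comparison}.

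Take schemes for $(\pi,b,k)$ whose costs tend to $0$, and cut them after $R:=R(\zeta)$ stages. Let $H$ be the set of leaves with fewer than $R$ completed stages. At such a leaf $\Pi_T>\zeta$, so the probability of $H$ tends to $0$. Let $j$ be given by Lemma \ref{blame}. The profile $\sigma$ follows the scheme. At $h\in H$, it switches to a profile that achieves the minmax of Player $j(h)$ for the weights $\pi^{[T]}$. After the other leaves it is arbitrary.

Let Player $i$ use any strategy $\tau^i$, and let $z_T$ be the promise at the leaf reached. By (\ref{move}),
\[
\E^k_{\tau^i,\sigma^{-i}}\Big(\sum_{m\le T}\pi_mg^i_m+\Pi_Tz^i_T\Big)=b^i .
\]
Recall that $z_T\ge v(k_{T+1})-4\zeta\ge-2$. Given the leaf $h$, the conditional expectation of $\sum_{m>T}\pi_mg^i_m-\Pi_Tz^i_T$ is at most:
\begin{itemize}
\item[-] $3\zeta$ if $T=R$,
\item[-] $4\zeta+o(1)$ if $h\in H$ and $j(h)=i$, by Lemma \ref{minmax} and (\ref{shift}),
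\item[-] $3$ otherwise. This case has probability $o(1)$, uniformly in $\tau^i$.
\end{itemize}
Hence $\beta_\pi(k,\sigma)\le b+4\zeta+o(1)$. Eventually $b+\delta/2\in D_\pi(k)$, a contradiction.
\end{proof}

\subsection{Proof of the comparison principle}\label{comp}
We need two facts from real analysis. Call $z$ \textit{generic} if every $u(\cdot,k)$ has a second-order Taylor expansion at $z$, and if the Taylor polynomials of $u(\cdot,k)$ and $u(\cdot,k')$ coincide whenever $u(z,k)=u(z,k')$.

Almost every point is generic. Indeed, the expansions exist almost everywhere by Alexandrov's theorem \citep[Theorem A.2]{CIL92}. Moreover, almost every point of $\{u(\cdot,k)=u(\cdot,k')\}$ is a density point of this set, and at such a point two expansions must agree.

The second fact is Jensen's lemma \citep[Lemma A.3]{CIL92}, in a version for global maxima.

\begin{lemma}\label{jensen}
Let $G$ be continuous and semiconvex on a convex compact set $B\subset\R^N$. Assume that it has a unique maximizer $z_0$, which is interior to $B$. For $\alpha>0$, let $\Sigma_\alpha$ be the set of points that maximize $G(z)-\ell\cdot z$ over $B$ for some $|\ell|\le\alpha$. Then $\Sigma_\alpha$ has positive measure, and it shrinks to $z_0$ as $\alpha\to0$.
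\end{lemma}
\begin{proof}
The second claim follows from compactness. Let $\alpha$ be small, and let $z_1,z_2\in\Sigma_\alpha$ correspond to $\ell_1,\ell_2$. At the interior point $z_l$, the function $G$ is differentiable with gradient $\ell_l$, and
\[
0\le G(z_l)+\ell_l\cdot(z-z_l)-G(z)\le C|z-z_l|^2\quad\text{on }B.
\]
Hence $(\ell_2-\ell_1)\cdot\xi-C|\xi|^2\le C|z_1-z_2|^2$ whenever $z_2+\xi\in B$. Taking $\xi=(\ell_2-\ell_1)/(2C)$ gives $|\ell_2-\ell_1|\le2C|z_1-z_2|$. Thus a Lipschitz map sends $\Sigma_\alpha$ onto a ball.
\end{proof}

\begin{proof}[Proof of Proposition \ref{comparison}]
Suppose that $F(z):=\max_k(w-u)(z,k)$ is positive somewhere. Step 1 selects a generic contact point, and Step 2 builds a finite control problem at this point. Step 3 uses $u$ to show that the value of this problem vanishes in the limit. Step 4 uses $w$ to reach a contradiction.

\medskip\noindent\textbf{Step 1. A generic contact point.}
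Since $w\le\zeta^2$, (\ref{ir}) shows that $F(z)>0$ implies $z\ge-5/4$. On $\Omega:=[-3,\infty)^N$, the function $\phi(z):=\sum_i\log(z^i+4)$ is nonnegative and tends to infinity with $|z|$. Fix $\eta>0$ so small that
\[
M:=\max_\Omega(F-\eta\phi)\ge2d\eta .
\]
Let $z_0$ be a maximizer, and $B:=\{z\in\Omega\mid\|z-z_0\|_\infty\le3\}$. Fix $\kappa\in(0,M]$ such that $\eta\phi(z)+4\kappa|z|^2$ is concave on $B$.

Lemma \ref{jensen} applies to $F-\eta\phi-\kappa|z-z_0|^2$. It gives a generic point $z^*$ and a function
\[
\chi(z)=\eta\phi(z)+\kappa|z-z_0|^2+\ell\cdot z+\text{constant}
\]
such that $F\le\chi$ on $B$, with equality at $z^*$. We can take $\ell$ and $z^*-z_0$ as small as we wish. Then $\chi(z^*)$ is close to $F(z_0)\ge M$, and $\nabla\chi(z^*)$ is close to $\eta\nabla\phi(z_0)$. For $\bar g\in[-1,1]^N$ we have $\nabla\phi(z_0)\cdot(z_0-\bar g)\le d$. We may therefore assume that $\|z^*-z_0\|_\infty\le1/2$, that $\chi(z^*)>0$, and that for $z$ near $z^*$ and all such $\bar g$,
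\[
\nabla\chi(z)\cdot(z-\bar g)-2\chi(z)\le-5M/4 .
\]

Consider $z$ near $z^*$, a small $\lambda$, and a $\lambda$-move such that $z'\in B$ for every outcome. We have $(1-\lambda)(z'-z)=y+\lambda z$, and $\chi(z)+3\kappa|z|^2$ is concave on $B$. Hence
\begin{align*}
(1-\lambda)^2\,\E\chi(z')&\le(1-\lambda)^2\chi(z)+\lambda(1-\lambda)\nabla\chi(z)\cdot(z-\E g)-3\kappa\E|y+\lambda z|^2\\
&\le\chi(z)-\kappa(\lambda+\E|y|^2).
\end{align*}
Set $\hat w_\pi:=w_\pi-\chi$. If in addition $\lambda=\lambda_0$ and $z'\ge v(k')-2\zeta$ for every outcome, Lemma \ref{sub} yields
\begin{equation}\label{strict}
\hat w_\pi(z,k)\le(1-\lambda)^2\,\E\,\hat w_{\pi^{[1]}}(z',k')-\kappa(\lambda+\E|y|^2).
\end{equation}
Moreover, $w-\chi\le u$ on $B\times K$, with equality at some $(z^*,k^*)$. Let
\[
u^*:=u(z^*,k^*),\qquad L:=\{k\in K\mid u(z^*,k)=u^*\}.
\]
Since $\chi(z^*)>0$, we have $u^*<\zeta^2$. Since $z^*$ is generic, the functions $u(\cdot,k)$, $k\in L$, have the same second-order Taylor polynomial $Q$ at $z^*$.

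\medskip\noindent\textbf{Step 2. A finite control problem.}
We choose $\delta$, then $t$, then $\rho$ in $(0,1)$, each small enough given the previous ones. The constants in $O(\cdot)$ depend only on the objects of Step 1. Let $U\subset B$ be the closed ball with center $z^*$ and radius $2t$, and let $Q^\pm(z):=Q(z)\pm2\delta|z-z^*|^2$. For $t$ small,
\begin{equation}\label{taylor}
Q^-(z)+\delta|z-z^*|^2\le u(z,k)\le Q^+(z)-\delta|z-z^*|^2\qquad\text{on }U\times L .
\end{equation}
For each $k'\in K$, cover the compact set
\[
\{y\in[-2,2]^N\mid u(z^*+y,k')\le u^*+\sqrt\rho\}
\]
by finitely many closed balls of radius $\rho$ centered in this set. Let $Y(k')$ be their union. A move is \textit{allowed} if $y(a,k')\in Y(k')$ for every outcome.

Given a move, an outcome is \textit{inner} if $k'\in L$ and $|y(a,k')|\le t$, and \textit{outer} otherwise. Let $1_\In$ be the indicator of inner outcomes, and let $p_\In$ and $p_\Out$ be the probabilities of the two kinds. For a $\lambda$-move, a promise $z$ and a polynomial $P$ of degree at most $2$, set
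\[
S:=\lambda+\E(1_\In|y|^2)+t^2p_\Out,\qquad
\LL(z,P):=\E\Big(1_\In\big[(1-\lambda)^2P(z')-P(z)\big]\Big).
\]

Let $|z-z^*|\le\rho$ and $\lambda\le\rho$. For any $\lambda$-move, $|z'-z^*-y|=O(\rho)$. In particular, $z'\in U$ for inner outcomes. If the move is allowed, we claim that:
\begin{itemize}
\item[(a)] for every outcome, $z'\ge v(k')-\zeta$ and $z'\in B$,
\item[(b)] for every outer outcome, $u(z',k')-\kappa|y|^2\le u^*+2\sqrt\rho-\kappa t^2$,
\item[(c)] $|\LL(z,Q^\pm)-\LL(z^*,Q)|\le\kappa S/8$.
\end{itemize}
Indeed, $u(z',k')\le u^*+2\sqrt\rho<\zeta^2$. With (\ref{ir}) this gives (a), and it gives (b) when $|y|>t$. If $|y|\le t$ and $k'\notin L$, then $u(z',k')=u(z^*,k')+O(t)$, and $u(z^*,k')\ne u^*$. For $t$ small, this forces $u(z^*,k')<u^*$, and then $u(z',k')\le u^*-\kappa t^2$. This proves (b).

For (c), write $P(z)=P_0+P_1\cdot z+z^\top P_2z$ with $P_2$ symmetric. Then
\[
(1-\lambda)^2P(z')-P(z)=\nabla P(z)\cdot y+y^\top P_2y-\lambda\big[(2-\lambda)P_0+P_1\cdot(z+y)\big].
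\]
When $(z^*,Q)$ is replaced by $(z,Q^\pm)$, the gradient changes by $O(\rho)$, the matrix by $2\delta$ in norm, and the bracket by $O(\delta+\rho)$. Since $\E y=-\lambda\E g$, we have $|\E(1_\In y)|=O(\lambda+p_\Out)$. Thus $\LL$ changes by $O(\delta+\rho/t^2)S$, which proves (c).

For $\lambda\in(0,1)$, $c\in\R^L$ and $k\in L$, define
\[
\Phi_\lambda c(k):=\inf\Big\{\LL(z^*,Q)-\frac\kappa2S+(1-\lambda)^2\,\E\big(1_\In c(k')\big)\Big\},
\]
where the infimum is over allowed $\lambda$-moves at $k$, and $\inf\emptyset=+\infty$. Let $\omega:=\delta\rho^2/2$. The map $c\mapsto\min(\omega,\max(0,\Phi_\lambda c))$ is a contraction of $[0,\omega]^L$. Let $c_\lambda$ be its fixed point. Then
\begin{equation}\label{obst}
c_\lambda(k)>0\ \Rightarrow\ c_\lambda(k)\le\Phi_\lambda c_\lambda(k),\qquad\quad
c_\lambda(k)<\omega\ \Rightarrow\ c_\lambda(k)\ge\Phi_\lambda c_\lambda(k).
\end{equation}

The map $\lambda\mapsto c_\lambda$ is $s$-regular. This is clear if some $Y(k')$ is empty. Otherwise, select for each $(k,a,k')$ one of the balls that make up $Y(k')$, and require $y(a,k')$ to lie in that ball for moves at $k$. The resulting fixed points belong to one semialgebraic family. Its parameters are $g,q,L,z^*,Q,\kappa,t,\omega,\rho$ and the centers of the selected balls. This is the second family used in the choice of $s$. For each $\lambda$, some selection achieves all the infima $\Phi_\lambda c_\lambda(k)$, and thus has fixed point $c_\lambda$. There are finitely many selections, so by semialgebraicity one of them does so for all small $\lambda$.

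In the last two steps, $o(1)$ refers to $\pi\to0$, with $\delta,t,\rho$ fixed. We set $\nu_r:=\|c_{\lambda_{r+1}}-c_{\lambda_r}\|_\infty$. By Lemma \ref{var}, $\sum_{r<R(\theta)}\nu_r=o(1)$ for each $\theta$.

\medskip\noindent\textbf{Step 3. We have $c_0=0$.}
Suppose that $c_0(k_0)=3\epsilon>0$ for some $k_0\in L$. Take a sequence $\pi\to0$ along which $u_\pi(z^*,k_0)\to u^*$. Fix $\theta\in(0,1)$ with $\theta^2\omega<\epsilon$, and let $R:=R(\theta)$. For $r\le R$, define
\[
e_r:=\max_{(z,k)\in U\times L}\big[Q^-(z)+c_{\lambda_r}(k)-u_{\pi^{[r]}}(z,k)\big].
\]
Then $e_0\ge3\epsilon-o(1)$. By (\ref{shift}), (\ref{relax}) and (\ref{taylor}), the bracket is at most $c_{\lambda_r}(k)-\delta|z-z^*|^2+o(1)$. In particular, $e_R\le\omega+o(1)$. We claim that, far enough in the sequence,
\begin{equation}\label{rec1}
r<R\ \text{ and }\ e_r\ge\epsilon\quad\Longrightarrow\quad e_r\le(1-\lambda_r)^2(e_{r+1}+\nu_r).
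\end{equation}
By induction, (\ref{rec1}) gives $\Pi_r^2e_r\ge e_0-\sum_{l<r}\nu_l\ge2\epsilon$ for all $r\le R$. For $r=R$, this contradicts the choice of $\theta$.

To prove (\ref{rec1}), write $\lambda:=\lambda_r$ and $c:=c_{\lambda_r}$, and let $(z,k)$ achieve $e_r$. The bound on the bracket gives $c(k)>0$ and $|z-z^*|\le\rho$. Hence
\[
u_{\pi^{[r]}}(z,k)=Q^-(z)+c(k)-e_r\le u^*+O(\rho).
\]
Take the move given by Lemma \ref{super} for $(\pi^{[r]},z,k)$. By (\ref{relax}), every outcome satisfies $u(z^*+y,k')\le u^*+O(\rho)+o(1)$, so this move is allowed.

Let $\Xi:=(1-\lambda)^2(e_{r+1}+\nu_r)-e_r$. For an inner outcome, $u_{\pi^{[r+1]}}(z',k')\ge Q^-(z')+c(k')-\nu_r-e_{r+1}$. Lemma \ref{super} then yields
\[
(1-\lambda)^2Q^-(z')-Q^-(z)+(1-\lambda)^2c(k')\le c(k)+\Xi .
\]
Using (\ref{obst}), then (c), then this inequality, we obtain
\[
c(k)\le\LL(z,Q^-)-\frac{3\kappa}8S+(1-\lambda)^2\,\E(1_\In c(k'))\le p_\In\big(c(k)+\Xi\big)-\frac{3\kappa}8S .
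\]
Since $c(k)>0$ and $S>0$, it follows that $\Xi>0$. This proves (\ref{rec1}).

\medskip\noindent\textbf{Step 4. Contradiction.}
By Step 3 and (\ref{obst}), $\Phi_\lambda c_\lambda\le c_\lambda$ for all small $\lambda$. Take a sequence $\pi\to0$ along which $\hat w_\pi(z^*,k^*)\to u^*$, and let $R:=R(1/2)$. For $r\le R$, define
\[
f_r:=\max_{(z,k)\in U\times L}\big[\hat w_{\pi^{[r]}}(z,k)-Q^+(z)-c_{\lambda_r}(k)\big].
\]
Then $f_0\ge-o(1)$. By (\ref{shift}), (\ref{relax}) and (\ref{taylor}), the bracket is at most $-\delta|z-z^*|^2+o(1)$. In particular, $f_R\le o(1)$. We claim that, far enough in the sequence,
\begin{equation}\label{rec2}
r<R\ \text{ and }\ f_r\ge-\omega\quad\Longrightarrow\quad f_r\le(1-\lambda_r)^2(f_{r+1}+\nu_r)-\frac\kappa8\lambda_r .
\end{equation}
Since $\Pi_R\to1/2$, an induction then shows that for all $r\le R$,
\[
\Pi_r^2f_r\ge f_0-\sum_{l<r}\nu_l+\frac\kappa8\sum_{l<r}\Pi_l^2\lambda_l\qquad\text{and}\qquad f_r\ge-\omega .
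\]
But $\sum_{l<R}\Pi_l^2\lambda_l=\sum_{l<R}\Pi_l\pi_{l+1}\ge1/4$. Thus $\Pi_R^2f_R\ge\kappa/32-o(1)$, which contradicts $f_R\le o(1)$.

To prove (\ref{rec2}), write again $\lambda:=\lambda_r$ and $c:=c_{\lambda_r}$, and let $(z,k)$ achieve $f_r$. The bound on the bracket gives $|z-z^*|\le\rho$. Hence
\[
\hat w_{\pi^{[r]}}(z,k)=Q^+(z)+c(k)+f_r\ge u^*-O(\rho).
\]
Since $\Phi_\lambda c(k)\le c(k)$, there is an allowed $\lambda$-move at $k$ with
\begin{equation}\label{good}
\LL(z^*,Q)+(1-\lambda)^2\,\E(1_\In c(k'))-c(k)\le\frac\kappa2S+\frac\kappa8\lambda\le\frac{5\kappa}8S .
\end{equation}
By (a), inequality (\ref{strict}) applies to this move and to the weights $\pi^{[r]}$. It reads $\E J\ge\kappa\lambda$, where
\[
J:=(1-\lambda)^2\hat w_{\pi^{[r+1]}}(z',k')-\hat w_{\pi^{[r]}}(z,k)-\kappa|y|^2 .
\]
Let $\Xi:=(1-\lambda)^2(f_{r+1}+\nu_r)-f_r$. For an inner outcome, the definition of $f_{r+1}$ gives
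\[
J\le(1-\lambda)^2Q^+(z')-Q^+(z)+(1-\lambda)^2c(k')-c(k)+\Xi-\kappa|y|^2 .
\]
For an outer outcome, $(1-\lambda)^2\hat w_{\pi^{[r+1]}}(z',k')\le u(z',k')+o(1)$, because $z'\in B$ and $u\ge0$. Then (b) gives $J\le O(\sqrt\rho)-\kappa t^2$. Taking expectations,
\[
0\le\LL(z,Q^+)+(1-\lambda)^2\,\E(1_\In c(k'))-c(k)+p_\Out\big(c(k)+O(\sqrt\rho)\big)+p_\In\Xi-\kappa S .
\]
For $\rho$ small, $c(k)+O(\sqrt\rho)\le\kappa t^2/8$, so the term in $p_\Out$ is at most $\kappa S/8$. With (c) and (\ref{good}), we get
\[
0\le\Big(\frac18+\frac58+\frac18-1\Big)\kappa S+p_\In\Xi .
\]
Hence $\Xi\ge\kappa S/8\ge\kappa\lambda/8$. This proves (\ref{rec2}), and the proposition.
\end{proof}

\subsection{An example}
We show that the exceptional set in Corollary \ref{cor} may be nonempty. In this example and the next one, payoffs are not rescaled to $[-1,1]$. In the initial state $k$, two players play the following game $G$ once:
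\begin{center}
\begin{tabular}{|c|c|c|}\hline
 & $C$ & $D$\\\hline
$C$ & $0,0$ & $-4,1$\\\hline
$D$ & $1,-4$ & $-1,-1$\\\hline
\end{tabular}
\end{center}
If they choose $a$, they receive $G(a)$. The state then enters a cycle of length two, in which the payoffs are $2G(a),0,2G(a),0,\dots$, regardless of the actions.

\begin{proposition}
In this game, $E^1_n(k)$ does not converge.
\end{proposition}
\begin{proof}
The $n$-stage game is equivalent to $G$ for $n$ odd, and to $(1+1/n)G$ for $n$ even. For $n$ odd, $(C,C)$ is a $1$-equilibrium, with payoff $(0,0)$.

Let $x$ and $y$ be the probabilities of $D$. In $G$, the best gains from deviating are $(1-x)(1+2y)$ and $(1-y)(1+2x)$. Their sum is $2+x+y-4xy$, which is at least $2$ when $x,y\le1/2$. For $n$ even, a $1$-equilibrium therefore has $x+y>1/2$. The sum of its payoffs is then at most $-3(x+y)+4xy\le-(x+y)<-1/2$.
\end{proof}

\section{Uniform approach}\label{uni}
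In the zero-sum case, one pair of strategies is approximately optimal in all long games \citep{MN81}. One may ask whether, in the same way, the profile $\sigma'$ of Theorem \ref{main} can be chosen independently of $\pi'$.

\begin{definition}
A vector $z$ is a \textit{uniform equilibrium payoff} at $k$ if, for all $\epsilon>0$, some profile is an $\epsilon$-equilibrium with payoff within $\epsilon$ of $z$ in the $n$-stage game starting at $k$, for all large $n$.
\end{definition}

Every uniform equilibrium payoff belongs to $E(k)$, and so does every limit point of exact equilibrium payoffs as $\pi\to0$. Consider the following absorbing game of \citet{S86}, where a star marks an absorbing payoff:
\begin{center}
\begin{tabular}{|c|c|c|}\hline
 & $L$ & $R$\\\hline
$T$ & $(1,0)^*$ & $(0,2)^*$\\\hline
$B$ & $(0,1)$ & $(1,0)$\\\hline
\end{tabular}
\end{center}
Sorin proved that $(1/2,2/3)$ is the only equilibrium payoff of the discounted games. He also proved that the uniform equilibrium payoffs form the segment
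\[
\{(a,2-2a)\mid1/2\le a\le2/3\},
\]
which does not contain this point. Here $E(k)$ contains both the point and the segment, so it is strictly larger than each of them.

\begin{proposition}
In Theorem \ref{main}, the profile $\sigma'$ cannot in general be chosen independently of $\pi'$.
\end{proposition}
\begin{proof}
In Sorin's game, let $\sigma$ be an equilibrium of a discounted game with small $\lambda$. A profile $\sigma'$ independent of $\pi'$ would be a $2\delta$-equilibrium of all long $n$-stage games, with payoff within $\delta$ of $(1/2,2/3)$ in each coordinate. Since $\delta$ is arbitrary, this point would be a uniform equilibrium payoff, which it is not.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Abreu et~al.(1990)]{APS90}
D.~Abreu, D.~Pearce, and E.~Stacchetti.
Toward a theory of discounted repeated games with imperfect monitoring.
\emph{Econometrica}, 58:1041--1063, 1990.

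\bibitem[Alon et~al.(2024)]{AGHSS24}
N.~Alon, B.~Gunby, X.~He, E.~Shmaya, and E.~Solan.
Identifying the deviator.
\emph{Annals of Applied Probability}, 34, 2024.

\bibitem[arXiv:2612.15000(2026)]{LA26}
Lim-average equilibrium in stochastic games.
Preprint arXiv:2612.15000, 2026.

\bibitem[Bewley and Kohlberg(1976)]{BK76}
T.~Bewley and E.~Kohlberg.
The asymptotic theory of stochastic games.
\emph{Mathematics of Operations Research}, 1:197--208, 1976.

\bibitem[Cardaliaguet et~al.(2012)]{CLS12}
P.~Cardaliaguet, R.~Laraki, and S.~Sorin.
A continuous time approach for the asymptotic value in two-person zero-sum repeated games.
\emph{SIAM Journal on Control and Optimization}, 50:1573--1596, 2012.

\bibitem[Crandall et~al.(1992)]{CIL92}
M.~G. Crandall, H.~Ishii, and P.-L. Lions.
User's guide to viscosity solutions of second order partial differential equations.
\emph{Bulletin of the American Mathematical Society}, 27:1--67, 1992.

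\bibitem[Dutta(1995)]{D95}
P.~K. Dutta.
A folk theorem for stochastic games.
\emph{Journal of Economic Theory}, 66:1--32, 1995.

\bibitem[Evans(1989)]{E89}
L.~C. Evans.
The perturbed test function method for viscosity solutions of nonlinear PDE.
\emph{Proceedings of the Royal Society of Edinburgh A}, 111:359--375, 1989.

\bibitem[Fudenberg and Yamamoto(2011)]{FY11}
D.~Fudenberg and Y.~Yamamoto.
The folk theorem for irreducible stochastic games with imperfect public monitoring.
\emph{Journal of Economic Theory}, 146:1664--1683, 2011.

\bibitem[H\"orner et~al.(2011)]{HSTV11}
J.~H\"orner, T.~Sugaya, S.~Takahashi, and N.~Vieille.
Recursive methods in discounted stochastic games: an algorithm for $\delta\to1$ and a folk theorem.
\emph{Econometrica}, 79:1277--1318, 2011.

\bibitem[Marlats(2015)]{M15}
C.~Marlats.
A folk theorem for stochastic games with finite horizon.
\emph{Economic Theory}, 58:485--507, 2015.

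\bibitem[Mertens and Neyman(1981)]{MN81}
J.-F. Mertens and A.~Neyman.
Stochastic games.
\emph{International Journal of Game Theory}, 10:53--66, 1981.

\bibitem[Neyman(2003)]{N03}
A.~Neyman.
Stochastic games: existence of the minmax.
In A.~Neyman and S.~Sorin, editors, \emph{Stochastic Games and Applications}. Kluwer, 2003.

\bibitem[Radner(1980)]{R80}
R.~Radner.
Collusive behavior in noncooperative epsilon-equilibria of oligopolies with long but finite lives.
\emph{Journal of Economic Theory}, 22:136--154, 1980.

\bibitem[Renault and Ziliotto(2020)]{RZ20}
J.~Renault and B.~Ziliotto.
Limit equilibrium payoffs in stochastic games.
\emph{Mathematics of Operations Research}, 45:889--895, 2020.

\bibitem[Shapley(1953)]{SH53}
L.~S. Shapley.
Stochastic games.
\emph{Proceedings of the National Academy of Sciences}, 39:1095--1100, 1953.

\bibitem[Sorin(1986)]{S86}
S.~Sorin.
Asymptotic properties of a non-zero sum stochastic game.
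\emph{International Journal of Game Theory}, 15:101--107, 1986.

\bibitem[Sorin(2002)]{S02}
S.~Sorin.
\emph{A First Course on Zero-Sum Repeated Games}.
Springer, 2002.

\bibitem[Vieille(2000)]{V00}
N.~Vieille.
Two-player stochastic games I and II.
\emph{Israel Journal of Mathematics}, 119:55--126, 2000.

\bibitem[Ziliotto(2016)]{Z16}
B.~Ziliotto.
General limit value in zero-sum stochastic games.
\emph{International Journal of Game Theory}, 45:353--374, 2016. arXiv:1410.5231.

\end{thebibliography}
\end{document}
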